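# Eigenvectors of non-Hermitian random band matrices: localization, delocalization and the crossover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bulk eigenvectors of an $N\times N$ non-Hermitian block band matrix with complex Gaussian entries undergo a localization transition at bandwidth $W\asymp\sqrt N$. Above this scale, their mass is spread evenly over the blocks. Below it, they decay exponentially on a scale of order $W^2$, and we find the decay rate with its exact constant. At the transition, the mass profile of a typical eigenvector converges to the exponential of a Brownian motion with drift. The proof rests on an exact formula for the law of the vector orthogonal to all but one row of the shifted matrix.

## 1. Introduction

Let $X$ be an $N\times N$ random matrix whose entries are independent, centered, and zero outside a band of width of order $W$. In their work on products of random matrices, which simplifies and extends [KOV], Chaudhuri, Jain and Pillai [CJP] point to the main obstacle in studying such structured matrices: one must locate the mass of a vector orthogonal to all rows of $X-z$ but one. Estimates of this kind gave the circular law for block band matrices of polynomially sublinear width [JJLO]. The circular law has since been proved for much narrower bands and more general variance profiles [T, H1, H2, HS].

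The circular law does not say where the eigenvectors live. For Hermitian band matrices, a transition from localized to extended eigenvectors at $W\asymp\sqrt N$ was predicted in [FM]. It was recently established by Yau and Yin [YY] and Erdős and Riabov [ER] on the extended side, and by Drogin [D] on the localized side. For non-Hermitian band matrices, weak delocalization estimates appear in [H1], and Shcherbina and Shcherbina [SS] found a crossover at $W\asymp\sqrt N$ in the correlations of characteristic polynomials. We know of no earlier proof of the transition for the eigenvectors themselves.

In this paper we prove both sides of the transition for the Gaussian block model, and describe the critical window.

### 1.1 The eigenvectors of the block band matrix

Fix $s\in(0,1/2)$, and let $N=LW$ with $L\ge2$. Let $S$ be the $L\times L$ tridiagonal matrix with $S_{x,x\pm1}=s$ and row sums equal to one. We consider

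$$
X=\begin{bmatrix}
X_{11}&X_{12}&&\\
X_{21}&X_{22}&\ddots&\\
&\ddots&\ddots&X_{L-1,L}\\
&&X_{L,L-1}&X_{LL}
\end{bmatrix},
$$

where the blocks are $W\times W$, all entries are independent, and those of $X_{xy}$ are centered circular complex Gaussians of variance $S_{xy}/W$. For $s=1/3$, all entries in the band have the same variance, except in the first and last diagonal blocks.

The *profile* of a unit vector $\psi=(\psi_1,\dots,\psi_L)\in(\mathbb C^W)^L$ is the sequence $t_x=\|\psi_x\|_2^2$. Eigenvectors are always unit right eigenvectors. For $|z|<1$, put

$$\xi(z)=4s(1-|z|^2)W.$$

Our main result describes all bulk eigenvectors at once.

**Theorem 1.1.** *Fix $\varepsilon\in(0,1)$ and $d>0$. There is $C=C(s,\varepsilon,d)$ such that, if $W\ge\max\{C,\log^6N\}$, the following holds with probability at least $1-N^{-d}$. For every eigenvalue $\lambda$ of $X$ with $|\lambda|\le1-\varepsilon$, there is $r\in[L]$ such that the profile of its eigenvector satisfies, for all $x\in[L]$,*

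$$
\left|\log\frac{t_x}{t_r}+\frac{|x-r|}{\xi(\lambda)}\right|
\le C\left(\sqrt{\frac{|x-r|\log N}{W}}+W^{-2/5}+|x-r|\,W^{-6/5}\right).\tag{1.1}
$$

The relevant parameter is therefore $L/W=N/W^2$. When it converges, so does the profile. Let $F\in C[0,1]$ be the piecewise linear function with $F(x/L)=Lt_x$ and $F(0)=Lt_1$.

**Theorem 1.2.** *Suppose that $W\to\infty$ and $N/W^2\to\tau\in[0,\infty)$. Choose an eigenvalue $\lambda$ of $X$ uniformly at random, and form $F$ from its eigenvector. Then $(\lambda,F)$ converges in law to $\big(\zeta,\ \mathrm e^{Y}/\int_0^1\mathrm e^{Y}\big)$, where*

$$
Y(x)=\sqrt\gamma\,B(x)-\frac\gamma2\,|x-U|,\qquad \gamma=\frac{\tau}{2s(1-|\zeta|^2)}.
$$

*Here $\zeta$ is uniform on the unit disc, $U$ is uniform on $[0,1]$, $B$ is a standard Brownian motion, and the three are independent.*

**Remark 1.3.** The same shape was found by Rifkind and Virág [RV] for the critical one-dimensional random Schrödinger operator. Our proof uses both the complex Gaussian law and the open block tridiagonal structure. We do not treat other entry laws, periodic bands, or local eigenvalue correlations.

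The proof starts from the Kac–Rice formula, which writes the law of an eigenvector in terms of the mean square of a determinant. This is familiar for Ginibre matrices [EKS, F]. For our matrix, the mean square can be written exactly as a sum of nonnegative local weights. The logarithmic increments of the profile then become part of a one-dimensional Gibbs measure, which we study in two steps.

- Configurations in which some variable is far from its typical value are excluded by a Peierls argument.
- On the remaining configurations, we translate the increments. A reflection symmetry cancels the leading error terms, and the density changes as it would for a Gaussian random walk with drift.

Our formula resembles the density of the $H^{2|2}$ sigma model [DSZ]. Translations of a random environment were used to prove localization in [Sch, CPSS].

### 1.2 Applications of Theorem 1.1

The first application is the transition itself.

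**Corollary 1.4.** *Under the assumptions of Theorem 1.1, with probability at least $1-N^{-d}$, every eigenvector $\psi$ with eigenvalue $|\lambda|\le1-\varepsilon$ has the following properties.*

1. *If $W\ge\sqrt{N\log N}$, then*
$$\|\psi\|_\infty^2\le \frac{C\log N}{N},\qquad \max_x|Lt_x-1|\le C\left(\frac{\sqrt{N\log N}}{W}+W^{-2/5}\right).$$
2. *We have $t_x\le\exp(-|x-r|/2\xi(\lambda))$ whenever $|x-r|\ge CW\log N$. Moreover,*
$$\log t_x=-(1+o(1))\,\frac{|x-r|}{\xi(\lambda)}\qquad\text{as }\ \frac{|x-r|}{W\log N}\to\infty.$$

Thus the mass of an eigenvector sits on $O(W^2\log N)$ consecutive coordinates, and its decay length is asymptotic to $4s(1-|\lambda|^2)W^2$ coordinates. By Theorem 1.2, a typical eigenvector has an asymptotically flat profile when $\tau=0$, and does not when $0<\tau<\infty$.

The proof also answers, for this model, the question about normal vectors discussed above. A *normal vector at $r$* is a unit vector annihilated by all rows of $X-z$ except one fixed row in block $r$.

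**Theorem 1.5.** *Under the assumptions of Theorem 1.1, let $|z|\le1-\varepsilon$.*

1. *For each $r$, with probability at least $1-N^{-d}$, the normal vector at $r$ satisfies (1.1) with $\lambda=z$ and this $r$.*
2. *The expected density of eigenvalues at $z$ is $(1+O(W^{-2/5}))N/\pi$. Given an eigenvalue at $z$, the law of the profile of its eigenvector is within $O(W^{-2/5})$, in total variation, of that of the normal vector at a uniformly random block.*

## 2. Proof of Theorem 1.1

Throughout, $|z|\le1-\varepsilon$, $a=|z|^2$ and $A=X-z$. The constants $C,c>0$ and $\vartheta\in(0,1)$ depend only on $s,\varepsilon,d$, and $W$ is sufficiently large. We write $\mathbf e_{x,i}$ for the $i$-th coordinate vector of block $x$. The *bond* $e\in[L-1]$ joins blocks $e$ and $e+1$.

### 2.1 The Kac–Rice formula

A profile with positive entries is determined by its increments $g_e=\log(t_{e+1}/t_e)$. Set $g_0=g_L=0$ and

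$$
\sigma=St,\qquad p_{xy}=\frac{S_{xy}t_y}{\sigma_x},\qquad
q_x=\frac{t_x}{\sigma_x}=\frac1{1-2s+s\,\mathrm e^{-g_{x-1}}+s\,\mathrm e^{g_x}}.
$$

Define $\mathcal A(g)=\sum_x\big(a(q_x-1)-\log q_x\big)$. After adding a telescoping sum, $\mathcal A(g)=\sum_x\Phi(g_{x-1},g_x)$, where

$$
\Phi(g_{x-1},g_x)=(1-a)\big[-\log q_x-s(g_x-g_{x-1})\big]+a\,(q_x-1-\log q_x).\tag{2.1}
$$

The second term is nonnegative. The bracket equals $\log\mathbb E\,\mathrm e^{\eta}-\mathbb E\eta$, where $\eta$ takes the values $-g_{x-1},0,g_x$ with probabilities $s,1-2s,s$. It is convex, with a nondegenerate minimum $0$ at the origin. Hence it is at least $c\,(\varphi(g_{x-1})+\varphi(g_x))$, where $\varphi(g)=\min\{g^2,|g|\}$.

For a unit vector $\psi$, let $\mathbb E_\psi$ denote expectation conditional on $A\psi=0$. Let the columns of $B_0$ be an orthonormal basis of $\psi^\perp$, and put

$$
\mathcal D(w)=\mathbb E_\psi\big|\det(w,AB_0)\big|^2,\qquad
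\omega(g)=\frac1\pi\left(\frac{W^W\mathrm e^{-aW}}{(W-1)!}\right)^{L}\mathrm e^{-W\mathcal A(g)}.
$$

**Lemma 2.1.** *Take $\psi=\sum_x\sqrt{t_x}\,\mathbf e_{x,1}$ in the definition of $\mathcal D$.*

1. *The pairs $(\lambda,g)$ formed from the eigenvalues and eigenvectors of $X$ have intensity $\omega(g)\mathcal D(\psi)\,d^2z\,dg$. Under the intensity measure, given $(\lambda,g)$, the directions of the blocks of the eigenvector are independent and uniform.*
2. *The increments of the normal vector at $r$ have density*
$$
\omega(g)\,\frac{\pi\sigma_r}{W}\,\mathbb E_\beta\Big[\mathrm e^{Waq_r\beta}\big(\beta\,\mathcal D(\mathbf e_{r,1})+(1-\beta)\,\mathcal D(\mathbf e_{r,2})\big)\Big],
$$
*where $\beta$ has the $\mathrm{Beta}(1,W-1)$ distribution.*

*Proof.* Almost surely, the eigenvalues are simple, the normal vector is unique up to phase, and none of these vectors has a zero coordinate. Indeed, the exceptions lie in an algebraic set. This set is proper, since it misses a tridiagonal matrix with ones next to the diagonal and large, widely separated diagonal entries.

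We use the Kac–Rice formula [AW, Theorem 6.2]. Let $G$ be a smooth Gaussian field from an open subset of $\mathbb R^m$ to $\mathbb R^m$, with nondegenerate values and almost surely no degenerate zeros. Then its zeros have intensity $p_{G(u)}(0)\,\mathbb E\big[|\det G'(u)|\,\big|\,G(u)=0\big]$.

Apply this in charts to $(z,[\psi])\mapsto A\psi$, on the set where all $t_x>0$. The real Jacobian is $|\det(\psi,AB_0)|^2$, and the density of $A\psi$ at zero is

$$\prod_x\big(W/\pi\sigma_x\big)^W\mathrm e^{-Waq_x}.$$

The Fubini–Study volume of projective space induces the measure $\pi^{N-1}\prod_x\big(t_x^W/(W-1)!\big)\,dg$. The product of the last two expressions is $\omega(g)\,dg$. The law of $X$ is invariant under conjugation by block diagonal unitaries, and (1) follows.

For (2), fix $z$ and delete a row $i$ in block $r$. This divides the density at zero by $(W/\pi\sigma_r)\exp(-Waq_r\beta)$, where $\beta=|\psi_i|^2/t_r$. The Jacobian becomes $|\det(\mathbf e_i,AB_0)|^2$, which does not involve the deleted row. A block diagonal rotation takes $\psi$ to the stated form and $\mathbf e_i$ to $\sqrt\beta\,\mathbf e_{r,1}+\sqrt{1-\beta}\,\mathbf e_{r,2}$, up to phase. The cross term in $\mathcal D$ vanishes, because changing the phase of $\mathbf e_{r,2}$ fixes $\psi$. Finally, under the Fubini–Study measure, $\beta$ is independent of $g$ and has the stated law. ∎

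### 2.2 An exact formula

We need two kinds of notation. The first is a set of matrices indexed by the bonds $x-1,x$ at block $x$:

$$
b_x=\begin{pmatrix}-p_{x,x-1}\\p_{x,x+1}\end{pmatrix},\qquad
V_x=\begin{pmatrix}p_{x,x-1}&0\\0&p_{x,x+1}\end{pmatrix}-b_xb_x^T,\qquad
R_x=\begin{pmatrix}\mathrm e^{g_{x-1}/4}&0\\0&\mathrm e^{-g_x/4}\end{pmatrix},
$$

$$
K_x(\kappa)=R_x\Big(q_x^{-1}V_x+\frac{aW}{\kappa}\,b_xb_x^T\Big)R_x,\qquad 1\le\kappa\le\infty.
$$

For $x=1,L$ we drop the absent bond. When needed, we extend these objects by zero to all bonds.

Write $p_\pm=p_{x,x\pm1}$. The matrix $V_x+\alpha b_xb_x^T$ has diagonal entries $p_\pm(1-p_\pm+\alpha p_\pm)$ and determinant $p_-p_+\big(p_{xx}+\alpha(p_-+p_+)\big)$. Consequently, every principal minor of $K_x(\kappa)$ satisfies

$$
\mathrm e^{-C(1+|g_{x-1}|+|g_x|)}\le\det K_x(\kappa)[O]\le W\mathrm e^{C(1+|g_{x-1}|+|g_x|)}.\tag{2.2}
$$

Second, an *occupation* is an array $n=(n_{xy})_{|x-y|\le1}$ of nonnegative integers with $k_y:=\sum_xn_{xy}\le W-1$. Put $J_0=J_L=0$ and

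$$
j_y=W-1-k_y,\qquad J_e=n_{e,e+1}-n_{e+1,e},\qquad m_x=1+J_{x-1}-J_x,
$$

$$
\Pi(n)=\prod_y\ (k_y+1)\cdot\frac{\mathrm e^{-aW}(aW)^{j_y}}{j_y!}\cdot k_y!\prod_x\frac{S_{xy}^{n_{xy}}}{n_{xy}!}.
$$

Each block thus contributes $k_y+1$ times a Poisson probability and a multinomial probability.

Abbreviate $K_x=K_x(k_x+1)$. For formal variables $u_1,\dots,u_L$, let

$$K(u)=\sum_xu_xK_x,\qquad \mathbf b(u)=\sum_x\frac{u_x\sqrt{t_x}}{k_x+1}R_xb_x.$$

An *assignment* gives each bond to one of its two endpoints. Let $O_x$ be the set of bonds given to $x$. Since $K(u)$ is tridiagonal,

$$
\det K(u)=\sum_{\text{assignments}}\ \prod_xu_x^{|O_x|}\det K_x[O_x].\tag{2.3}
$$

Comparing partial sums of exponents shows that $u_r\prod_xu_x^{|O_x|}=u^m$ if and only if

$$J_e=\mathbf 1\{e<r\}-\mathbf 1\{e\in O_e\}\quad\text{for all }e.\tag{2.4}$$

We call $n$ *$r$-admissible* if (2.4) holds for some assignment, which is then unique. Below, $[u^m]$ extracts the coefficient of $u^m$.

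**Proposition 2.2.**

1. *On $r$-admissible occupations, define*
$$
\mathbb Q_r(dg,n)=\frac{t_r\,\mathrm e^{-W\mathcal A(g)}}{\sqrt{t_1t_L}}\ \frac{\Pi(n)}{k_r+1}\ \Theta_r\prod_{x\ne r}\det K_x[O_x]\ dg,\tag{2.5}
$$
$$
\Theta_r=q_r^{-1}\,\mathbb E_\beta\Big[\mathrm e^{Waq_r\beta}\Big(\beta\det K_r(\infty)[O_r]+\frac{(1-\beta)k_r}{W-1}\det K_r(k_r)[O_r]\Big)\Big],
$$
*where the last term is omitted if $k_r=0$. Then $\mathbb Q_r$ is a probability measure, and its $g$-marginal is the law of the increments of the normal vector at $r$.*

2. *The eigenvector intensity $\omega(g)\mathcal D(\psi)\,dg$ is the $g$-marginal of*
$$
\mathbb M(dg,n)=\frac W\pi\,\frac{\mathrm e^{-W\mathcal A(g)}}{\sqrt{t_1t_L}}\,\Pi(n)\,[u^m]\Big(\sum_r\frac{u_rt_r}{k_r+1}\det K(u)-aW\,\mathbf b(u)^T\operatorname{adj}K(u)\,\mathbf b(u)\Big)dg.\tag{2.6}
$$
*Moreover, $0\le\mathbb M\le CNW\sum_r\mathbb Q_r$.*

*Proof.* Let $B_1$ have as its columns the vectors $\sum_{x>e}\sqrt{t_x}\,\mathbf e_{x,1}$, one for each bond $e$, and the vectors $\mathbf e_{y,i}$ with $i\ge2$. Since $A\psi=0$ and $|\det(\psi,B_1)|^2=\prod_xt_x$,

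$$\mathcal D(w)=\mathbb E_\psi|\det(w,AB_1)|^2\Big/\prod_xt_x.$$

We call the columns $A\mathbf e_{y,i}$, $i\ge2$, *ordinary*. The conditioning does not affect them. The other $L$ columns, namely $w$ and the bond columns, are *special*.

Let $\eta_y$ be the $i$-th entry of $X_{xy}\psi_y$. In row $(x,i)$, the only nonzero entries of the bond columns are $-\eta_{x-1}$ at bond $x-1$ and $\eta_{x+1}$ at bond $x$. The $\eta_y$ are independent Gaussians of variances $\sigma_xp_{xy}/W$, conditioned to have sum $z\sqrt{t_x}\,\mathbf 1\{i=1\}$.

Suppose first that $w=\sum_xw_x\mathbf e_{x,1}$ with real $w_x$. The special parts of the rows are then independent. In block $x$ they have covariance $\Sigma_x=(\sigma_x/W)V_x$. They are centered, except in row $(x,1)$, where the mean is $\mathbf f_x=(w_x,\,z\sqrt{t_x}\,b_x)$.

Expand the determinant in the entries of $X$ that lie in ordinary columns. Distinct monomials are orthogonal. A monomial selects $k_y$ ordinary columns in block $y$ and matches $n_{xy}$ of them to rows in block $x$. Each of the other $j_y$ ordinary columns contributes $-z$ and uses its own row. So block $x$ has $k_x+1$ available rows, of which $k_x+1-\sum_yn_{xy}=m_x$ are left for the special columns. Given the selected columns and the leftover rows, the number of matchings is

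$$\prod_x(k_x+1-m_x)!\ \prod_yk_y!\Big/\prod_{x,y}n_{xy}!.$$

For independent random vectors $\chi_1,\dots,\chi_L\in\mathbb C^L$,

$$\mathbb E|\det(\chi_1,\dots,\chi_L)|^2=[u_1\cdots u_L]\det\sum_iu_i\,\mathbb E\chi_i\chi_i^*.$$

The right side is symmetric and multilinear in the second moment matrices, and vanishes if a rank one matrix occurs twice. Of the $\binom{k_x+1}{m_x}$ choices of leftover rows in block $x$, a fraction $m_x/(k_x+1)$ contain row $(x,1)$. Summing over these choices is therefore the same as using $m_x$ copies of $\Sigma_x+\mathbf f_x\mathbf f_x^*/(k_x+1)$ and multiplying by $\binom{k_x+1}{m_x}$. Hence

$$
\mathbb E_\psi|\det(w,AB_1)|^2=\sum_n\prod_y\left[\binom{W-1}{k_y}a^{j_y}k_y!\,(k_y+1)!\prod_x\frac{(S_{xy}/W)^{n_{xy}}}{n_{xy}!}\right][u^m]\det\sum_xu_x\Big(\Sigma_x+\frac{\mathbf f_x\mathbf f_x^*}{k_x+1}\Big).\tag{2.7}
$$

Multiply row and column $e$ of the last matrix by $\sqrt W(t_et_{e+1})^{-1/4}$. Its bond part becomes $K(u)$. The determinant of the original matrix is that of the new one times $W^{1-L}\prod_xt_x/\sqrt{t_1t_L}$. Also, $\omega(g)$ times the product of the brackets in (2.7) equals $\pi^{-1}W^L\mathrm e^{-W\mathcal A}\Pi(n)$. Taking $w=\psi$ and expanding along the row and column of $w$ gives (2.6).

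For $w=\mathbf e_{r,1}$, the same expansion replaces the polynomial in (2.6) by $u_r\det K(u)/(k_r+1)$, with $K_r$ changed to $K_r(\infty)$.

For $w=\mathbf e_{r,2}$, row $(r,2)$ is used by $w$. So column $(r,2)$ must be selected, which multiplies the binomial coefficient in (2.7) by $k_r/(W-1)$. Block $r$ now has $k_r$ available rows, with $m_r-1$ left for the bond columns. Thus $(k_r+1)!$ becomes $k_r!$, and $K_r$ becomes $K_r(k_r)$. Substituting these two cases into Lemma 2.1(2), and using (2.3), proves (1).

Finally, each summand of (2.7) is a nonnegative quadratic form in $w$. By Cauchy–Schwarz, its value at $\psi$ is at most $L\sum_rt_r$ times its value at $\mathbf e_{r,1}$. Since $q_r\le C$ and $\mathbb E\beta=1/W$, we have $\Theta_r\ge cW^{-1}\det K_r(\infty)[O_r]$. This gives the bounds on $\mathbb M$. ∎

### 2.3 Atypical configurations

An occupation is determined by $J$ and $\nu=(k_x,n_{x+1,x})_x$. Let $\mathcal G(\eta)$ be the set of $(g,\nu)$ such that

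$$
|g_x|\le\eta,\qquad\Big|\frac{k_x}W-(1-a)\Big|\le\eta,\qquad\Big|\frac{n_{x+1,x}}W-s(1-a)\Big|\le\eta
$$

for all $x$ for which these variables are defined. From now on, $\delta=W^{-2/5}$ and $\mathcal G=\mathcal G(\delta)$.

**Lemma 2.3.** *For every $r$, we have $\mathbb Q_r\big(\mathcal G(\delta/2)^c\big)\le L\exp(-cW^{1/5})$.*

*Proof.* Define

$$\mathcal E_x=\varphi(g_x)+\Big(\frac{k_x}W-(1-a)\Big)^2+\Big(\frac{n_{x+1,x}}W-s(1-a)\Big)^2,$$

omitting the last term for $x=L$. Outside $\mathcal G(\delta/2)$, there is $x_0$ with $\mathcal E_{x_0}>\delta^2/4$. Let $\epsilon>0$ be a small constant, and let $I$ be the maximal interval containing $x_0$ on which $\mathcal E_x>\epsilon\delta^2$. Then

$$
\sum_{x\in I}\mathcal E_x\ge\frac{\delta^2}4+\epsilon\delta^2(|I|-1),\qquad \mathcal E_x\le\epsilon\delta^2\ \text{ at the neighbors of }I.\tag{2.8}
$$

Fix $I$. Condition on $J$ and on the variables $(g_x,\nu_x)$ with $x\notin I$, and assume the second condition in (2.8). Let $H$ be the product of the factors in (2.5) that depend on the remaining variables. They belong to the blocks in $I$ and to the block immediately to its right, whose Poisson factor is not included. We also include the factors indexed by $I$ in

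$$
\frac{t_r}{\sqrt{t_1t_L}}=\prod_e\mathrm e^{\mu_eg_e},\qquad
\mu_e=\begin{cases}1/2,&e<r,\\-1/2,&e\ge r.\end{cases}\tag{2.9}
$$

We first bound $H$ from above. The inequality $\log(1-\beta)+q\beta\le q-1-\log q$, together with $a<1$ and $q_r\le C$, gives

$$\mathbb E_\beta\,\mathrm e^{Waq_r\beta}\le CW\exp\big(Wa(q_r-1-\log q_r)\big).$$

So the exponential growth of $\Theta_r$ is absorbed by the second term of (2.1). We use the first term of (2.1) for $g$, the Poisson and binomial tail bounds for $\nu$, and (2.2) for the minors. Factors $\mathrm e^{C|g_x|}$ are absorbed by $\mathrm e^{-cW\varphi(g_x)}$. The result is

$$H\le W^{C|I|}\exp\Big(-cW\sum_{x\in I}\mathcal E_x\Big).$$

For a lower bound, take $|g_x|\le1/W$, $j_x=\lfloor aW\rfloor$ and $n_{x+1,x}=\lfloor s(1-a)W\rfloor$ for $x\in I$. Stirling's formula, (2.2), and the quadratic vanishing of $\Phi$ at the origin give

$$H\ge W^{-C|I|}\exp(-CW\epsilon\delta^2).$$

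The constants in both bounds do not depend on $\epsilon$. The conditional probability of the first condition in (2.8) is therefore at most

$$W^{C|I|}\exp\Big(-cW\delta^2\big(\tfrac14+\epsilon(|I|-1)\big)+CW\epsilon\delta^2\Big).$$

Choose $\epsilon$ small. Since $W\delta^2=W^{1/5}\gg\log W$, summing over $I$ and $x_0$ completes the proof. ∎

### 2.4 Typical configurations

With $\nu$ fixed, $J_e$ enters $\Pi$ only through the multinomial factor of block $e+1$. Increasing $J_e$ by one moves one unit from $n_{e+1,e+1}$ to $n_{e,e+1}$. Hence, on $\mathcal G(2\delta)$ and for $|J_e|\le1$,

$$
\Pi(n)=\Pi_0(\nu)\prod_e\pi_e(J_e),\qquad \pi_e(J_e)=1+O(\delta),\tag{2.10}
$$

where $\pi_e$ depends only on $\nu$ and $J_e$.

For $0\le\theta\le1-c$, the moments of $\beta$ give

$$\mathbb E_\beta\,\mathrm e^{W\theta\beta}=\sum_{i\ge0}\theta^i\prod_{l<i}(1+l/W)^{-1}=\frac1{1-\theta}+O(1/W).$$

The derivative of this series in $\theta$ is bounded. Since $k_r/W=1-a+O(\delta)$ on $\mathcal G(2\delta)$, we obtain there

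$$
\Theta_r=(1+O(\delta))\det K_r[O_r],\qquad \partial_{g_e}\log\Theta_r=O(1).\tag{2.11}
$$

Let $\rho(g,\nu)$ be the density of $(g,\nu)$ under $\mathbb Q_r$, and put

$$v=\frac1{2s(1-a)W}=\frac2{\xi(z)}.$$

The next lemma says that, along intervals, $\rho$ behaves like a product of Gaussian densities with means $v\mu_e$ and variance $v$.

**Lemma 2.4.** *On $\mathcal G(2\delta)$, for every interval $I$ of bonds,*

$$
\sum_{e\in I}\partial_{g_e}\log\rho=\sum_{e\in I}\Big(\mu_e-\frac{g_e}v\Big)+O\big(W(\delta+|I|\delta^3)\big).
$$

*Proof.* By (2.5) and (2.9), $\rho=\exp\big(\sum_e\mu_eg_e-W\mathcal A(g)\big)Z(g,\nu)$, where $Z$ is a sum over assignments.

We begin with $\mathcal A$. The function $\Phi(g_-,g_+)$ is invariant under the reflection $(g_-,g_+)\mapsto(-g_+,-g_-)$, so $(\partial_-+\partial_+)\Phi$ is odd under it. The only odd linear and quadratic forms are the multiples of $g_-+g_+$ and of $g_+^2-g_-^2$. Since $\Phi(g,g)=s(1-a)g^2+O(g^4)$,

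$$(\partial_-+\partial_+)\Phi=s(1-a)(g_-+g_+)+c'(g_+^2-g_-^2)+O(\delta^3)$$

for a bounded constant $c'$. The quadratic terms telescope, and each end of $I$ contributes $O(\delta)$. Hence

$$\sum_{e\in I}\partial_{g_e}\mathcal A=2s(1-a)\sum_{e\in I}g_e+O(\delta+|I|\delta^3).$$

Next, by (2.2), (2.10) and (2.11), $Z$ is a function of $\nu$ times the partition function of a nearest neighbor chain with two states per bond. All its weights lie between positive constants. By Doeblin's condition, bounded local observables at distance $l$ in such a chain have covariance $O(\vartheta^l)$.

The derivative $\partial_{g_e}\log Z$ is the mean of a bounded local observable, namely the logarithmic derivative of the weights of blocks $e$ and $e+1$. Away from the blocks $1,r,L$, both the weights and this observable are within $O(\delta)$ of their values at $g=0$, $k_x+1=(1-a)W$ and $\pi_e=1$. These values define a homogeneous chain on $\mathbb Z$. Interpolate between the two sets of logarithmic weights and sum the covariances. This shows that $\partial_{g_e}\log Z$ is within

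$$O\big(\delta+\vartheta^{\operatorname{dist}(e,\{1,r,L\})}\big)$$

of the corresponding mean in the homogeneous chain. Reflection about the midpoint of $e$ preserves that chain and changes the sign of the observable, so this mean is zero. Therefore $\sum_{e\in I}|\partial_{g_e}\log Z|\le C(1+|I|\delta)$, which is within the stated error. ∎

**Proposition 2.5.**

1. *For an interval $I$ of $\ell$ bonds, let $T_I=\sum_{e\in I}(g_e-v\mu_e)$. Then, for all $\theta\ge0$,*
$$\mathbb Q_r\Big(\mathcal G\cap\big\{|T_I|\ge\theta+C(\delta+\ell\delta^3)\big\}\Big)\le2\exp(-cW\theta^2/\ell).$$
2. *Suppose that $W\to\infty$, $L/W\to\tau<\infty$ and $r/L\to x_0$. Then, under $\mathbb Q_r$, the function $F$ converges in law to $\mathrm e^Y/\int_0^1\mathrm e^Y$, where $Y(x)=\sqrt\gamma B(x)-\frac\gamma2|x-x_0|$ and $\gamma=\tau/(2s(1-a))$.*

*Proof.* Let $h=\sum_ih_i\mathbf 1_{I_i}$, where the intervals $I_i$ are disjoint and $v|h_i|\le\delta$. For $(g,\nu)\in\mathcal G$, integrate Lemma 2.4 along the segment from $g$ to $g-vh$. This gives

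$$
\log\frac{\rho(g-vh,\nu)}{\rho(g,\nu)}=\sum_ih_iT_{I_i}-\frac v2\sum_ih_i^2|I_i|+O(\Delta),\qquad
\Delta=\sum_i|h_i|\big(\delta+|I_i|\delta^3\big).
$$

Exponentiating and integrating over $\mathcal G$,

$$
\int_{\mathcal G}\exp\Big(\sum_ih_iT_{I_i}\Big)d\mathbb Q_r=\exp\Big(\frac v2\sum_ih_i^2|I_i|+O(\Delta)\Big)\,\mathbb Q_r(\mathcal G-vh).\tag{2.12}
$$

For (1), use a single interval and bound the last probability by one. If $\theta\le2\delta\ell$, apply Markov's inequality with $h_1=\pm\theta/(2v\ell)$. If $\theta>2\delta\ell$, the event is empty, since $|T_I|\le2\delta\ell$ on $\mathcal G$.

For (2), take a fixed number of intervals and fixed $h_i$. Then $\Delta\to0$. The set $\mathcal G-vh$ contains $\mathcal G(\delta/2)$, so its probability tends to one by Lemma 2.3. Since $vL\to\gamma$, (2.12) shows that the increments of $\log t$ converge to those of $Y$ in finite dimensional distributions. By (1), and since $1\le\ell\le CW$,

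$$\int_{\mathcal G}T_I^4\,d\mathbb Q_r\le C\big((\ell/W)^2+\delta^4\big)\le C(\ell/L)^{8/5}.$$

Kolmogorov's criterion gives tightness. Exponentiating and normalizing proves (2). ∎

### 2.5 From normal vectors to eigenvectors

It remains to compare $\mathbb M$ with $\sum_r\mathbb Q_r$ more precisely.

**Lemma 2.6.** *As measures in $(g,\nu)$, on $\mathcal G$,*

$$\mathbb M=(1+O(\delta))\,\frac W\pi\sum_r\mathbb Q_r.$$

*Proof.* Fix $(g,\nu)\in\mathcal G$. For a polynomial $P(u)$, write $\langle P\rangle=\sum_J\Pi(n)[u^m]P$. By (2.3) and (2.11), the first term of (2.6) gives the asserted expression. So it suffices to prove that

$$
aW\,\big|\big\langle\mathbf b^T(\operatorname{adj}K)\,\mathbf b\big\rangle\big|\le\frac{C\delta}W\sum_rt_r\langle u_r\det K\rangle.\tag{2.13}
$$

The coordinates of $\mathbf b$ satisfy

$$
\mathbf b_e=\frac{s\sqrt{t_e}}{(1-a)W}\Big((1+O(\delta))u_e-(1+O(\delta))u_{e+1}\Big).\tag{2.14}
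$$

Since $K$ is tridiagonal, for $e\le e'$ we have

$$
(\operatorname{adj}K)_{ee'}=\pm\det K_{<e}\,\det K_{>e'}\prod_{x=e+1}^{e'}u_x\,K_x(x-1,x).
$$

Here $K_{<e}$ and $K_{>e'}$ are the principal submatrices on the indicated bonds. Expand their determinants over assignments, as in (2.3).

A term of $\mathbf b_{e'}(\operatorname{adj}K)_{ee'}$ consists of an assignment of the bonds outside $[e,e']$ and a choice of $u_{e'}$ or $u_{e'+1}$. Complete it to a full assignment by giving the bonds $e,\dots,e'-1$ to their right endpoints, and $e'$ to the chosen block. This map is injective and preserves the monomial in $u$.

For $1<x<L$, the matrix $K_x$ is uniformly positive definite and bounded, and its two diagonal entries agree up to $O(\delta)$. Hence $|K_x(x-1,x)|\le\vartheta K_x(x-1,x-1)$. The coefficient of our term is therefore at most $C\vartheta^{e'-e}\sqrt{t_{e'}}/W$ times the coefficient of the full assignment in (2.3), in absolute value.

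Now multiply by $\mathbf b_e$. Multiplying the monomial of a full assignment by $u_e$ or by $u_{e+1}$ gives, by (2.4), two vectors $J$ with entries in $\{-1,0,1\}$ that differ only at $e$. By (2.10), their weights agree up to a factor $1+O(\delta)$. The two terms of (2.14) thus cancel to this accuracy, and

$$
aW\,\big|\big\langle\mathbf b_e(\operatorname{adj}K)_{ee'}\mathbf b_{e'}\big\rangle\big|\le\frac{C\delta}W\,\vartheta^{e'-e}\sqrt{t_et_{e'}}\,\langle u_e\det K\rangle.
$$

Since $t_{e'}\le \mathrm e^{\delta(e'-e)}t_e$, summing over $e\le e'$ and using the symmetry of $K$ proves (2.13). ∎

We now deduce the results of the introduction.

*Proof of Theorem 1.5.* If $I$ consists of the bonds between $r$ and $x$, then $|T_I|$ is the left side of (1.1) with $\lambda=z$. Apply Proposition 2.5(1) with $\theta=C\sqrt{|x-r|\log N/W}$, and take a union bound over $x$. The assumption $W\ge\log^6N$ makes the probability in Lemma 2.3 smaller than any fixed power of $1/N$. This proves (1).

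By Proposition 2.2(2) and Lemma 2.3, the set $\mathcal G^c$ has mass $O(N^{-1})$ under both $\mathbb M$ and $W\sum_r\mathbb Q_r$. Lemma 2.6 then gives

$$
\Big\|\frac1N\,\mathbb M-\frac1{\pi L}\sum_r\mathbb Q_r\Big\|_{\mathrm{TV}}\le C\delta\tag{2.15}
$$

for the $g$-marginals, which proves (2). ∎

*Proof of Theorem 1.1.* By Proposition 2.2(2), the expected number of eigenvalues in $|\lambda|\le1-\varepsilon$ for which (1.1) fails for every $r$ is at most

$$CNW\int_{|z|\le1-\varepsilon}\sum_r\mathbb Q_r\big(\text{(1.1) fails for this }r\big)\,d^2z.$$

By Theorem 1.5(1), applied with $d+3$ in place of $d$, this is at most $N^{-d}$. ∎

*Proof of Theorem 1.2.* The pair $(\lambda,g)$ has law $N^{-1}\mathbb M(dg)\,d^2z$. By (2.15) and Proposition 2.5(2), the asserted convergence holds on $|z|\le1-\varepsilon$. This disc carries limiting mass $(1-\varepsilon)^2$, so letting $\varepsilon\to0$ completes the proof. ∎

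*Proof of Corollary 1.4.* If $W\ge\sqrt{N\log N}$, then (1.1) gives $|\log(t_x/t_r)|\le C(\sqrt{N\log N}/W+W^{-2/5})$ for all $x$. Since $\sum_xt_x=1$, the bound on the profile follows. By Lemma 2.1(1), each block of an eigenvector has a uniform direction under the intensity measure, whose total mass is $N$. A union bound therefore shows that, with the required probability, all coordinates in block $x$ of all eigenvectors have squared modulus at most $Ct_x\log N/W$. This proves (1).

For (2), the right side of (1.1) is at most $|x-r|/2\xi(\lambda)$ once $|x-r|\ge CW\log N$, and $t_r\le1$. This gives the upper bound. Also, (1.1) implies $t_x\le N^Ct_r$ for all $x$, so $\log t_r=O(\log N)$. The asymptotic formula now follows from (1.1). ∎

## References

[AW] J.-M. Azaïs and M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.

[CJP] R. Chaudhuri, V. Jain and N. S. Pillai, *Universality and least singular values of random matrix products: a simplified approach*, preprint, 2020.

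[CPSS] G. Cipolloni, R. Peled, J. Schenker and J. Shapiro, *Dynamical localization for random band matrices up to $W\ll N^{1/4}$*, Comm. Math. Phys. 405 (2024).

[D] R. Drogin, *Localization of one-dimensional random band matrices*, preprint, 2025.

[DSZ] M. Disertori, T. Spencer and M. R. Zirnbauer, *Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model*, Comm. Math. Phys. 300 (2010).

[EKS] A. Edelman, E. Kostlan and M. Shub, *How many eigenvalues of a random matrix are real?*, J. Amer. Math. Soc. 7 (1994).

[ER] L. Erdős and V. Riabov, *The zigzag strategy for random band matrices*, preprint, 2025.

[F] Y. V. Fyodorov, *On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry*, Comm. Math. Phys. 363 (2018).

[FM] Y. V. Fyodorov and A. D. Mirlin, *Scaling properties of localization in random band matrices: a σ-model approach*, Phys. Rev. Lett. 67 (1991).

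[H1] Y. Han, *The circular law for random band matrices: improved bandwidth for general models*, preprint, 2024.

[H2] Y. Han, *The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law*, arXiv:2609.01295.

[HS] Y. Han and Z. Song, *A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices*, arXiv:2611.25547.

[JJLO] V. Jain, I. Jana, K. Luh and S. O'Rourke, *Circular law for random block band matrices with genuinely sublinear bandwidth*, J. Math. Phys. 62 (2021).

[KOV] P. Kopel, S. O'Rourke and V. Vu, *Random matrix products: universality and least singular values*, Ann. Probab. 48 (2020).

[RV] B. Rifkind and B. Virág, *Eigenvectors of the 1-dimensional critical random Schrödinger operator*, Geom. Funct. Anal. 28 (2018).

[Sch] J. Schenker, *Eigenvector localization for random band matrices with power law band width*, Comm. Math. Phys. 290 (2009).

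[SS] M. Shcherbina and T. Shcherbina, *Characteristic polynomials of non-Hermitian random band matrices*, preprint, 2025.

[T] K. Tikhomirov, *On pseudospectrum of inhomogeneous non-Hermitian random matrices*, preprint, 2023.

[YY] H.-T. Yau and J. Yin, *Delocalization of one-dimensional random band matrices*, preprint, 2025.
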